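\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}
\title{The Physics of Lost Information:\\ Correlation Entropy and the Second Law\\ in a Hard-Sphere Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The information that a closed system appears to lose as it equilibrates is stored in correlations. We calculate how much is stored at each order, for deterministic hard spheres in the Boltzmann--Grad limit. The result holds for all times, to leading order in the departure from equilibrium. It yields a second law for the fine-grained entropy: an observer who knows the exact state of any fraction $\alpha<1$ of the molecules loses information monotonically. For $\alpha$ near one, the loss takes place within a bounded window around the time $\lambda^{-1}\log[1/(1-\alpha)]$, where $\lambda$ is the top eigenvalue of an explicit collision operator. The proof shows that the Liouville flow converges in mean square to an isometric evolution of collision trees.
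\end{abstract}

\section{Entropy and Correlation: The Dilute Gas}

Gibbs' entropy of an isolated gas never changes, while Boltzmann's grows. The difference is an entropy of correlation~\cite{Jaynes}, and Adami~\cite{Adami} made this balance the basis of an information-theoretic second law: the joint entropy is constant, and the growth of the per-particle entropies is offset by correlations that the observer no longer tracks. He located these correlations at high order, rather than among two or three molecules, and considered them calculable only in special cases. Balian~\cite{Balian} describes the same process as a cascade from each order of correlation to the next. Neither account says how much information is found at a given order at a given time.

Rigorous kinetic theory has settled the first level of the cascade. Lanford~\cite{Lanford} derived Boltzmann's equation from hard spheres for short times, and Deng, Hani and Ma~\cite{DHM} did so for as long as its solution remains regular. Near equilibrium, the linearized equation was derived for short times in~\cite{BLLS} and for all times in~\cite{BGS,BGSSlong}. Beyond the first level, the cumulants are known for short times~\cite{BGSSstat} and the Gaussian fluctuations at equilibrium for all times~\cite{BGSSfluct}. The balance between entropy production and {\em total} correlation is taken up in an appendix of~\cite{Cerc}. Closest to our question, Bodineau, Gallagher and Saint-Raymond~\cite{BGS} split a perturbation of a hard-disk gas into $n$-body components and bounded their $L^2$ norms uniformly in time. To our knowledge, the limits of such norms have not been determined for $n\ge2$.

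In the following we determine all of them, for all times, and show that they account for all of the information. This section states the results, and Sections~\ref{sec:trees}--\ref{sec:long} derive them.

\subsection{The Gas}

The molecules are spheres of diameter $\varepsilon$ on the three-dimensional unit torus, with coordinates $z=(x,v)$. Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $dz=M(v)\,dx\,dv$. Finite sets of molecules are written as capital letters, and their unions as sums. We integrate over them with the measure
\begin{equation}
\int dZ\,F(Z)=\sum_{n\ge0}\frac{\mu^n}{n!}\int F(\{z_1,\dots,z_n\})\,dz_1\cdots dz_n\;,\qquad \mu=\varepsilon^{-2}\;,
\end{equation}
which we call {\em mass}. Let $\chi(X)=1$ if no two spheres of $X$ overlap, and $\chi(X)=0$ otherwise. The equilibrium ensemble is $\chi(X)\,dX$, normalized, and $\E$ is its expectation. The hard-sphere flow $T_t$ is defined almost everywhere~\cite{Alexander} and preserves this ensemble. Null sets will be ignored. The Boltzmann--Grad limit is $\varepsilon\to0$.

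A collision with unit normal $\omega$ turns $(v,v_*)$ into $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Define
\begin{equation}
d\kappa_v=M(v_*)\,((v-v_*)\cdot\omega)_+\,dv_*\,d\omega\;,\quad \nu(v)=\int d\kappa_v\;,\quad d\Gamma=\tfrac12\,dz\,d\kappa_v\;.
\end{equation}
The collision frequency satisfies $\nu\ge\nu_0=\sqrt{8\pi}$ and is comparable to $1+|v|$. With the usual notation $\Delta g=g'+g_*'-g-g_*$, the linearized Boltzmann equation is
\begin{equation}
\partial_tg_t+v\cdot\nabla_xg_t=Lg_t\;,\qquad Lg=\int\Delta g\,d\kappa_v\;,\qquad g_0=g\;,
\end{equation}
and its $H$-theorem reads
\begin{equation}
\|g\|^2-\|g_t\|^2=\int_0^tdu\int(\Delta g_u)^2\,d\Gamma\;.\label{Hthm}
\end{equation}
Throughout, $\|\cdot\|$ is the $L^2$ norm on the space in question.

We use two classical facts about this equation. The operators $f\mapsto\int(f'+f_*')\,d\kappa_v$ and $f\mapsto\int f_*\,d\kappa_v$ are compact and self-adjoint in $L^2(M\,dv)$, and bounded in the norm $\sup e^{-|v|^2/4}|f|$~\cite{Grad}. Also, $\|g_t\|\to0$ as $t\to\infty$ if $g$ is orthogonal to the conserved quantities $1$, $v$ and $|v|^2$~\cite{Ukai}.

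\subsection{Information}

Let us prepare the gas at time zero by weighting the equilibrium ensemble with $\prod_ie^{\gamma g(z_i)}$, where $g$ is bounded and $\gamma$ is small. An observer's information is the entropy deficit of what she sees, that is, the relative entropy of her data with respect to equilibrium. To first order in $\gamma$, the prepared state has density $1+\gamma\sqrt\mu\,\zeta(g)$, where
\begin{equation}
\zeta(g)=\mu^{-1/2}\Big(\sum_{z\in X}g(z)-\E\sum_{z\in X}g(z)\Big)\;.
\end{equation}

Our first observer sees each molecule independently with probability $\alpha$. At time $t$ she measures the set $X_\alpha(t)$ of visible molecules with unlimited precision. The density of her data is the conditional expectation of the full density, so at fixed $\varepsilon$ her information is
\begin{equation}
I=\tfrac12\gamma^2\mu\,V_\varepsilon(\alpha,t)+O(\gamma^3)\;,\qquad V_\varepsilon(\alpha,t)=\big\|\E[\zeta(g)\,|\,X_\alpha(t)]\big\|^2\;.\label{info}
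\end{equation}
Thus $V_\varepsilon$ is the Fisher information about $\gamma$, divided by $\mu$.

Our second observer knows all correlation functions up to order $n$ at time $t$. An {\em $n$-body observable} is a function $\sum_{A\subset X,\,|A|\le n}f(A)$, where $f$ is bounded but otherwise arbitrary, and may depend on $\varepsilon$. Let $\Pi_n(t)$ be the orthogonal projection onto the closed span of the $n$-body observables of $T_tX$. Among all perturbations that agree with his data, $\Pi_n(t)\zeta(g)$ has the least norm, and hence the largest entropy to second order. His information, in the units of (\ref{info}), is $\|\Pi_n(t)\zeta(g)\|^2$.

\subsection{Information and the Second Law}

Both quantities are governed by a branching process. In this process a particle of velocity $v$ splits into $(v',v_*')$ at rate $d\kappa_v$, and into $(v,v_*)$ at the same rate. Let $N_t$ be the number of particles descended from one of velocity $v$, and let $a_t(v)$ be the expectation of $\alpha^{N_t}$. Then
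\begin{equation}
\partial_ta=\int(a'a_*'+a\,a_*-2a)\,d\kappa_v\;,\qquad a_0=\alpha\;.\label{aeq}
\end{equation}

\begin{theorem}\label{thm1}
For every bounded $g$, every $t\ge0$ and every $\alpha\in[0,1]$, $V_\varepsilon(\alpha,t)$ converges as $\varepsilon\to0$ to
\begin{equation}
V(\alpha,t)=\alpha\|g_t\|^2+\int_0^tds\int a_s(v)\,a_s(v_*)\,(\Delta g_{t-s})^2\,d\Gamma\;.\label{main}
\end{equation}
Write $V(\alpha,t)=\sum_{n\ge1}\alpha^nW_n(t)$. Then for every $n$,
\begin{equation}
\lim_{\varepsilon\to0}\|\Pi_n(t)\zeta(g)\|^2=W_1(t)+\dots+W_n(t)\;.\label{orders}
\end{equation}
\end{theorem}

So $W_n(t)\ge0$ is the information stored in correlations of order exactly $n$. The first term, $W_1=\|g_t\|^2$, is Boltzmann's. The information destroyed by a collision at time $t-s$ is found, at time $t$, at the order $N_s+N_s^*$ given by two independent branching processes. Setting $\alpha=1$ and using (\ref{Hthm}), we obtain
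\begin{equation}
\sum_{n\ge2}W_n(t)=\|g\|^2-\|g_t\|^2\;.\label{sumrule}
\end{equation}
This is Adami's balance, resolved order by order. It also shows that no information escapes to orders that diverge as $\varepsilon\to0$.

The constancy of the joint entropy is the case $\alpha=1$. Every other positive value of $\alpha$ behaves differently. Let $\lambda$ be the top of the spectrum in $L^2(M\,dv)$ of
\begin{equation}
\cA f=\int(f'+f_*'+f_*-f)\,d\kappa_v\;.
\end{equation}
The trial function $f=1$ gives $\lambda\ge2\int\nu M\,dv$, twice the mean collision frequency.

\begin{theorem}\label{thm2}
Let $g$ be orthogonal to $1$, $v$ and $|v|^2$, and let $0<\alpha<1$. Then $V(\alpha,t)\to0$ as $t\to\infty$, and for $t<t'$
\begin{equation}
V(\alpha,t)-V(\alpha,t')\ge\alpha(1-\alpha)\big(\|g_t\|^2-\|g_{t'}\|^2\big)\ge0\;.\label{second}
\end{equation}
With $t_\alpha=\lambda^{-1}\log[1/(1-\alpha)]$,
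\begin{equation}
\lim_{r\to\infty}\liminf_{\alpha\to1}V(\alpha,t_\alpha-r)=\|g\|^2\;,\qquad
\lim_{r\to\infty}\limsup_{\alpha\to1}V(\alpha,t_\alpha+r)=0\;.\label{cutoff}
\end{equation}
\end{theorem}

In terms of the $W_n$, Eq.~(\ref{cutoff}) says that at late times the information sits at orders comparable to $e^{\lambda t}$. This has a counterpart in quantum chaos. Kinetic equations for two replicas, similar to (\ref{aeq}), were obtained diagrammatically by Aleiner, Faoro and Ioffe~\cite{AFI}, and a modified collision operator was used to compute scrambling rates in~\cite{GSS}. The $W_n$ are a classical analogue of the operator size distribution~\cite{RSS}.

\subsubsection{Example: Pair Correlations}

Since $N_s=1$ with probability $e^{-2\nu(v)s}$,
\begin{equation}
W_2(t)=\int_0^tds\int e^{-2(\nu(v)+\nu(v_*))s}\,(\Delta g_{t-s})^2\,d\Gamma\;.
\end{equation}
Take $g$ independent of $x$, with $\Delta g\not\equiv0$. It lies in the domain of $L$, so $\Delta g_u$ is continuous in $L^2(d\Gamma)$. Both $W_2(t)$ and the sum (\ref{sumrule}) then equal $t\int(\Delta g)^2d\Gamma+o(t)$. At early times, therefore, pair correlations carry essentially {\em all} of the lost information. The picture of~\cite{Adami}, in which few-body correlations are unimportant, applies once several mean free times have passed.

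\section{Collision Trees}\label{sec:trees}

We now construct the limit of the Liouville flow. It acts on signed trees of the kind introduced by Lanford~\cite{Lanford}, which we use as coordinates of a Hilbert space.

\subsection{Branches and Trees}

A {\em branch} $\beta$ of duration $s$ is obtained by following a sphere backward from time $s$ to time zero. The sphere moves freely except at finitely many {\em nodes}. Suppose it is at $(x,v)$ when it reaches a node. The node carries a sign and parameters $(v_*,\omega)$:
\begin{itemize}
\item at a $(+)$ node a partner is placed at $x-\varepsilon\omega$, and the two continue backward with velocities $(v',v_*')$;
\item at a $(-)$ node a partner is placed at $x+\varepsilon\omega$, and the two continue backward with velocities $(v,v_*)$.
\end{itemize}
Each then follows a branch of its own, and all other contacts are disregarded. The measure $d\beta$ has a factor $du\,d\kappa_v$ for a node at time $u$, and includes the sum over shapes and signs. The {\em amplitude} of a branch is
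\begin{equation}
w(\beta)=\mathrm{sign}(\beta)\,\exp\Big(-\int_\beta\nu\Big)\;.
\end{equation}
Here the sign is the product over the nodes, and the time integral runs over all segments.

Observe that $w(\beta)^2d\beta$ is the probability of the history $\beta$ in our branching process, whose total splitting rate is $2\nu$. That process does not explode. Indeed, a split raises $\sum(1+|v|^2)$ by $1+|v_*|^2$, so the drift of this sum is at most a constant times the sum itself. Hence, if $|\beta|$ is the number of {\em leaves} (spheres at time zero),
\begin{equation}
\int w(\beta)^2\,d\beta=1\;,\qquad\int\alpha^{|\beta|}w(\beta)^2\,d\beta=a_s(v)\;.\label{norm}
\end{equation}

A {\em tree} $\theta$ consists of a root and two branches. The root is a pair of approaching spheres $(x-\varepsilon\omega/2,v)$ and $(x+\varepsilon\omega/2,v_*)$ at a time $s>0$, and the branches $\beta,\beta_*$ of duration $s$ end in these spheres. We identify trees that differ by exchanging the two spheres, and put $d\theta=ds\,d\Gamma\,d\beta\,d\beta_*$. A single point $z$ counts as a tree with one leaf, with measure $dz$. The space
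\[
\cH=L^2(d\theta)=\bigoplus_{n\ge1}\cH_n\;,
\]
graded by the number of leaves, does not depend on $\varepsilon$.

Let $P_t=\exp t(v\cdot\nabla_x+L)$. We define an evolution $U_t$ on $\cH$ as follows. For $h\in\cH_1$, the one-leaf part of $U_th$ is $P_th$, and
\begin{equation}
(U_th)(\theta)=\Delta(P_{t-s}h)\,w(\beta)\,w(\beta_*)\quad\text{if the root time is }s<t\;.\label{U1}
\end{equation}
For $\Phi\in\cH_n$ with $n\ge2$, take a tree with root time $s>t$ and cut it at time $t$. This leaves an upper tree $\theta^t$, with times counted from $t$, and branches $\beta_i$ of duration $t$. Then
\begin{equation}
(U_t\Phi)(\theta)=\Phi(\theta^t)\prod_iw(\beta_i)\;.\label{U2}
\end{equation}
All other components vanish. By (\ref{Hthm}) and (\ref{norm}), each $U_t$ is an isometry. Since amplitudes multiply under cutting, $U_{t+u}=U_uU_t$.

\subsection{Trees as Observables}

Let $\cC\subset\cH$ be the dense subspace of bounded functions supported on trees with a bounded number of leaves, bounded root time and bounded speeds, whose one-leaf part is a trigonometric polynomial in $x$. Write $Z_\theta$ for the set of leaves of $\theta$, and associate with $\Phi\in\cC$ the kernel
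\[
\varphi(Z)=\sum_{\theta:\,Z_\theta=Z}\Phi(\theta)\;.
\]
Trading a relative position for the time and normal of a contact gives the Jacobian $\varepsilon^2((v-v_*)\cdot\omega)_+$. Collisions preserve this factor as well as $MM_*\,dv\,dv_*$, so
\begin{equation}
\int dZ\,\varphi(Z)F(Z)=\mu\int d\theta\,\Phi(\theta)F(Z_\theta)\;.\label{jac}
\end{equation}

The definition of the ensemble gives the Georgii--Nguyen--Zessin identity~\cite{NZ}
\begin{equation}
\E\sum_{A\subset X}F(A,X\setminus A)=\int dA\;\E[\chi(X+A)F(A,X)]\;.\label{gnz}
\end{equation}
In particular, a given sphere overlaps the gas with probability $O(\mu\varepsilon^3)=O(\varepsilon)$. Adapting the multiple integrals of the Poisson process~\cite{LP} to hard spheres, we define
\begin{equation}
\delta\varphi(X)=\sum_{A\subset X}\int dB\,(-1)^{|B|}\chi(X+B)\,\varphi(A+B)\;,\qquad J\Phi=\mu^{-1/2}\,\delta\varphi\;.\label{wick}
\end{equation}
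With $D_ZG(X)=\sum_{S\subset Z}(-1)^{|Z\setminus S|}G(X+S)$, Eq.~(\ref{gnz}) yields
\begin{equation}
\E[G\,\delta\varphi]=\int dZ\,\varphi(Z)\,\E[\chi(X+Z)D_ZG]\;,\qquad\E|\delta\varphi|\le\int dZ\,2^{|Z|}|\varphi(Z)|\;.\label{dual}
\end{equation}
Splitting the subsets in (\ref{wick}) shows that, when $\chi(X+Q)=1$,
\begin{equation}
\delta\varphi(X+Q)=\sum_{A\subset Q}\delta\varphi_A(X)\;,\qquad\varphi_A(B)=\varphi(A+B)\,\chi(Q+B)\;.\label{shift}
\end{equation}
Theorem~\ref{thm1} will follow from the next statement.

\begin{theorem}\label{thm3}
For all $\Phi,\Psi\in\cC$ and all $t\ge0$,
\begin{equation}
\lim_{\varepsilon\to0}\|(J\Phi)\circ T_t-J\Psi\|=\|U_t\Phi-\Psi\|\;.\label{strong}
\end{equation}
\end{theorem}

We shall compute the matrix elements of the flow for short times only. Because their limit is an isometry, nothing is lost in the limit, and the convergence holds in mean square. Mean-square approximations can then be iterated, since the true flow preserves the norm.

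\section{Short-Time Theory}

\subsection{Accidental Contacts}

In this subsection all numbers of points and lines, all speeds, and the time horizon $\bar t$ are bounded independently of $\varepsilon$. Constants may depend on these bounds. The horizon will always be large enough to contain the trees under consideration.

A {\em line} is a free motion, defined on $[-\bar t,\bar t\,]$. Two lines {\em touch} while their distance is at most $\varepsilon$, and {\em meet} at an instant when they begin to touch.

The {\em tracks} of a set $Z$ are the lines that its molecules might follow. The free line of each point is a track, born at time zero. An {\em encounter} is a meeting, after their births, of two tracks descended from disjoint subsets of $Z$. The two lines that a collision would produce are further tracks, born at the encounter, and the old tracks are kept. The number of tracks is bounded. We call $Z$ {\em regular} if $\chi(Z)=1$ and every meeting of two tracks after their births is an encounter. The true trajectories of any subset of a regular set follow tracks. In general, the {\em paths} of $Z$ are its tracks together with the true trajectories of its non-overlapping subsets, each evolving in isolation.

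Given a base set $B$ and a further set $Y$, start from the blocks $B$ and $\{y\}$, $y\in Y$. Whenever paths of two different blocks first touch during $[0,\bar t\,]$, {\em merge} these blocks. We say that $Y$ is {\em attached} to $B$ if one block remains. This is so whenever encounters or true collisions connect all of $Y$ to $B$. A union of attached sets is attached.

Suppose now that $B$ is regular and that its tracks belong to a family $\cL$ of lines, which may contain other lines too. The family is {\em $\eta$-separated} if its velocities differ pairwise by at least $\eta$. An attached set $Y$ is {\em $\eta'$-tame} if:
\begin{enumerate}
\item[(i)] every merge is an encounter, and so involves four lines, two incoming and two outgoing (we call the outgoing lines and the free lines of $Y$ {\em new});
\item[(ii)] a new line touches another new line, or a line of $\cL$, only if both are among the four lines of one merge, and then only during a single interval that contains the time of the merge;
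\item[(iii)] $\cL$ together with the new lines is $\eta'$-separated.
\end{enumerate}
In that case $B+Y$ is regular, and its only encounters are those of $B$ and the merges.

\begin{lemma}\label{geo}
{\rm(a)} The sets attached to $B$ have bounded mass, uniformly in $B$.
{\rm(b)} Fix $\eta>0$. The mass of the attached sets that are not $\eta'$-tame tends to zero as $(\varepsilon,\eta')\to(0,0)$, uniformly in regular $B$ and $\eta$-separated $\cL$.
\end{lemma}

\pf (a) Fix the velocities and the sequence of merging blocks. For each merge, take the position $y$ of one block relative to the other as a variable. Up to translation, the paths of both blocks depend only on the variables of earlier merges. So $y$ lies within $\varepsilon$ of boundedly many curves of bounded length, a set of volume $O(1/\mu)$. Integrate, starting with the last merge.

(b) We go through the merges in order. Assume that each block formed so far is tame in isolation, counting the lines of $\cL$ with the block of $B$. It suffices to show that the next block is tame outside a set of vanishing mass, since later merges are bounded as in (a).

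The next merge is either an initial overlap, of volume $O(\varepsilon^3)$, or an encounter of tracks $c$ and $d$ at a time $s$ with normal $\omega$. Here $c$ belongs to a block not containing $B$. The configuration is thus parametrized by the initial velocities and the pairs $(s,\omega)$ of the merges, with bounded density and boundedly many discrete choices. Along any sequence we may assume that $\cL$ converges, and then all lines converge. By dominated convergence, it is enough to check the following at $\varepsilon=0$ for almost all parameters: all velocities are distinct, and a new line crosses another line only at a merge to which both belong.

First take lines $p$ in the block of $c$ and $q$ in the block of $d$, with $(p,q)\ne(c,d)$. The vector
\[
k=(v_p-v_c)-(v_q-v_d)
\]
is almost surely nonzero. If $p=c$, this is the induction hypothesis. If $p\ne c$, it follows by rescaling the initial velocities in the block of $c$, which rescales $v_p-v_c\neq0$. A common boost of these initial velocities fixes $k$ and moves $v_c-v_d$ freely. So $v_c-v_d$ and $v_p-v_q=v_c-v_d+k$ are almost surely linearly independent. The translations for which $c$ crosses $d$, and those for which $p$ crosses $q$, then form two non-parallel segments on the torus. These have finitely many common points, which excludes finitely many $s$. In particular, no third line passes through the merge point. The lines $c$ and $d$ cross a second time only if $v_c-v_d$ is parallel to a lattice vector.

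Now vary $\omega$. Each outgoing velocity sweeps a sphere, with an absolutely continuous law, and so does their difference. A line through the merge point crosses a given line at another time only if its velocity lies on one of countably many straight lines in $\mathbb R^3$. These meet the sphere in a null set. Equal velocities, and a second crossing of the two outgoing lines, are excluded in the same way.\done

From now on we say {\em tame}, with the understanding that $\varepsilon\to0$ first and $\eta'\to0$ afterwards. A set is tame in itself if it is tame relative to one of its points. For the leaves $Z_\theta$ of a tree, this fails only on a set of vanishing measure $d\theta$, by (\ref{jac}) and because a given set is the leaf set of boundedly many trees.

A tame set of $n$ points is the leaf set of at most one tree. Its $n-1$ encounters must be the nodes and the root, the merges fix the shape, and at each node the continuing line is the one that enters the next node.

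\subsection{Damage Clusters}

Let us add a set $S$ to the gas and compare the evolutions of $X$ and $X+S$ during $[0,\tau]$. The {\em damage cluster} $\cD\subset X$ consists of the molecules connected to $S$ by a chain of collisions, each occurring in at least one of the two evolutions. We call $Y$ {\em linked} to $S$ if $\chi(Y+S)=1$ and $Y$ is its own damage cluster. Put $\cE(Y)=\sum_{Y}|v|^2$.

\begin{lemma}\label{dam}
There is an absolute constant $\tau_0>0$ such that, for $\tau\le\tau_0$ and all $j$,
\begin{equation}
\int_{|Y|=j}dY\,\one\{Y\text{ linked to }S\}\,e^{\cE(Y)/3}\le C\,2^{-j}\;,
\end{equation}
where $C$ depends only on bounds for $|S|$ and $\cE(S)$.
\end{lemma}

\pf This is the cluster estimate of~\cite{BGSScluster}, applied to two evolutions at once. Merge blocks as before, but only at true collisions in either evolution. Let $m=j+|S|$ and $\cE=\cE(Y+S)$. Each block evolves in isolation until it merges, and conserves its energy. Given the earlier merges, the relative positions that produce the next merge during $ds$ have total volume at most
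\[
\pi\varepsilon^2\,ds\sum_{\rm evolutions}\ \sum_{\rm pairs}|v_p-v_q|\le2\pi\varepsilon^2m^{3/2}\cE^{1/2}\,ds\;.
\]
The $j$ merge times are ordered, and contribute $\tau^j/j!$. Use $\cE^{j/2}\le(6j)^{j/2}e^{\cE/12}$ and integrate over the Gaussian velocities. With the factor $\mu^j/j!$, the result is at most $C(c\tau)^jm^{2j}/(j!)^2$ for an absolute constant $c$. Since $m^j/j!\le e^m$, the lemma follows.\done

It is essential that $\tau_0$ does not depend on $S$. From here on $\tau\le\tau_0$.

For a collection $\cT$ of trajectories, let $\chi_\cT(X)=1$ if the gas started from $X$ never touches $\cT$, and $\chi_\cT(X)=0$ otherwise. The damage cluster equals $Y$ exactly when $Y$ is linked and the rest of the gas avoids both of its evolutions. So for $S\subset Z$, Eq.~(\ref{gnz}) gives
\begin{equation}
\E[\chi(X+Z)F(\cD,X\setminus\cD)]=\int_{\rm linked}dY\,\chi(Y+Z)\,\E[\chi_\cT(X)F(Y,X)]\;,\label{decomp}
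\end{equation}
where $\cT$ consists of the trajectories of $Y$ and of $Y+S$, and the points of $Z$ at time zero. Lemmas~\ref{geo} and~\ref{dam} now have the following consequence, if $Z$ is regular and its tracks lie in a separated family $\cL$. Outside an event of arbitrarily small probability, $\cD$ has bounded size and speeds and is tame relative to $Z$ and $\cL$. This event also contributes arbitrarily little to the expectation of anything bounded by $e^{\cE(\cD)/4}$ times a polynomial in $|\cD|$ and $\cE(\cD)$.

\subsection{The Undisturbed Gas}

Next we show that avoiding $\cT$ has no other effect on the gas nearby. We need the flux form of (\ref{gnz}), which follows from stationarity and $\mu\varepsilon^2=1$. Molecules meet a line $\ell$ of velocity $v$ with intensity $ds\,d\kappa_v$, at the point $y=(x_\ell(s)+\varepsilon\omega,v_*)$. At that instant the other molecules have weight $\chi(X+y)$ relative to equilibrium.

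\begin{lemma}\label{fresh}
Let $\cT$ be a union of boundedly many segments, within $[0,\tau]$, of lines of an $\eta$-separated family $\cL$. Let $\cT_s$ be its part before time $s$. The following hold uniformly as $\varepsilon\to0$.

{\rm(a)} Let $B$ be a set of points at time $\tau$ whose lines are further members of $\cL$, and touch neither $\cT$ nor each other during $[0,\tau]$. Then
\[
\E\big[\chi(X+B)\,|\chi_\cT(T_{-\tau}(X+B))-\chi_\cT(T_{-\tau}X)|\big]\to0\;.
\]

{\rm(b)} For $\ell\in\cL$ and $y$ as above,
\begin{equation}
\int_0^\tau\! ds\!\int\! d\kappa_v\,e^{|v_*|^2/4}\Big|\E\big[\chi(X+y)\chi_{\cT_s}(T_{-s}(X+y))\big]-\E\chi_{\cT_s}\Big|\to0\;,\label{flux}
\end{equation}
and $\E\chi_\cT=\exp(-\int_\cT\nu)+o(1)$.

{\rm(c)} Let $\Phi\in\cC\cap\cH_n$. Let $Q$ be a regular set of points of $\cT$ at time $\tau$, whose tracks from then on belong to $\cL$. With $\Sigma\varphi(Q)=\sum_{A\subset Q}\varphi(A)$,
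\[
\E\big[\chi_\cT(X)\big(\delta\varphi(T_\tau X+Q)-\delta\varphi(T_\tau X)\big)\big]=\Sigma\varphi(Q)\,\E\chi_\cT+o(1)\;.
\]
For arbitrary $\cT$ and non-overlapping $Q$ on it, the left side is bounded by $C(1+|Q|)^n$.
\end{lemma}

\pf (a) Run time backward and consider the damage cluster of $B$. The two indicators differ only if a trajectory of $B$ or of this cluster touches $\cT$, in one of the two evolutions. For a tame cluster this is excluded by the hypothesis and by (ii).

(b) Let $\rho>0$. By separation, all other lines of $\cL$ are farther than $\rho$ from $x_\ell(s)$, except for times $s$ in a set of measure $O(\rho)$. At the remaining times, and for bounded $v_*$, the backward line of $y$ touches $\cT_s$ only if $v_*$ lies in one of boundedly many cones of aperture $O(\varepsilon/\rho)$. This includes touching $\ell$ after winding around the torus. Discard these velocities, the large ones, and those within $\rho$ of a velocity of $\cL$. What we have discarded has arbitrarily small weight, and (a) applies to the rest. This proves (\ref{flux}).

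The gas overlaps the initial point of a segment with probability $O(\varepsilon)$. Every other first contact is counted by the flux. Hence
\[
\E\chi_{\cT_s}=1-\int_0^s\nu_\cT(u)\,\E\chi_{\cT_u}\,du+o(1)\;,
\]
where $\nu_\cT(u)$ is the sum of $\nu$ over the segments present at time $u$. Gronwall's inequality gives the exponential.

(c) Use (\ref{shift}). The terms with $|A|=n$ give $\Sigma\varphi(Q)$. For $A=\emptyset$, note that $\delta\varphi=\delta(\varphi\chi)$. The kernel $\varphi\chi-\varphi_\emptyset$ is supported on leaf sets that overlap $Q$. Their mass is $O(|Q|\mu\varepsilon^3)$ by Lemma~\ref{geo}(a), so by (\ref{dual}) this term is $O(|Q|\varepsilon)$.

For $0<|A|<n$, stationarity and (\ref{dual}) turn the term into
\[
\int dB\,\varphi_A(B)\,\E\big[\chi(X+B)\,D_B(\chi_\cT\circ T_{-\tau})\big]\;.
\]
Here $B$ is nonempty and attached to $A$, with time counted from $\tau$. Such sets have bounded mass, which proves the general bound. If $B$ is tame, its free lines touch $\cL$ or each other only from the time of a merge onward, and hence only after $\tau$. Then (a) applies to every subset of $B$, and the alternating sum $D_B$ tends to zero.\done

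\subsection{Evolving a Tree}

Fix $\Phi\in\cC\cap\cH_n$ and $\Psi\in\cC$, and let $G=\delta\varphi\circ T_\tau$. By (\ref{jac}) and (\ref{dual}), with $Z=Z_\theta$,
\begin{gather}
\E[J\Psi\cdot(J\Phi)\circ T_\tau]=\int d\theta\,\Psi(\theta)\sum_{S\subset Z}(-1)^{|Z\setminus S|}\Lambda(S)\;,\label{matrix}\\
\Lambda(S)=\E\big[\chi(X+Z)\big(G(X+S)-G(X)\big)\big]\;.\nonumber
\end{gather}
We claim that $\Lambda$ is uniformly bounded and that, for tame $Z$,
\begin{equation}
\Lambda(S)=\sum_{\theta':\,Z_{\theta'}\subset S}(U_\tau\Phi)(\theta')+o(1)\;.\label{claim}
\end{equation}
The alternating sum in (\ref{matrix}) then retains the trees with leaf set $Z$, of which $\theta$ is the only one. So the claim implies
\begin{equation}
\E[J\Psi\cdot(J\Phi)\circ T_\tau]\to\langle\Psi,U_\tau\Phi\rangle\qquad(0\le\tau\le\tau_0)\;.\label{weak}
\end{equation}

To prove the claim, apply (\ref{decomp}). The difference inside the expectation becomes
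\[
\delta\varphi(T_\tau X+T_\tau(Y+S))-\delta\varphi(T_\tau X+T_\tau Y)\;.
\]
Boundedness follows from Lemmas~\ref{dam} and~\ref{fresh}(c). For tame $Y$ we use Lemma~\ref{fresh}(c) twice, with $\cL$ the tracks of $Z+Y$. Reading (\ref{decomp}) backward, we obtain
\begin{equation}
\Lambda(S)=\E\big[\chi(X+Z)\big(\Sigma\varphi(T_\tau(\cD+S))-\Sigma\varphi(T_\tau\cD)\big)\big]+o(1)\;.\label{reduced}
\end{equation}

Suppose first that $n\ge2$, and let $\cD$ be tame. If $\varphi(A)\ne0$, each point of $A$ has an encounter after time $\tau$. New lines have none, because all merges are over by then. Hence $\Sigma\varphi(T_\tau\cD)=0$, and only molecules on tracks of $S$ contribute to the first term.

For a track $\ell$ of $S$, let $r_\ell(u)=1$ if a molecule of $X+S$ travels on it at time $u$, and $r_\ell(u)=0$ otherwise. By tameness, the first contact of $\ell$ with a molecule of $\cD$, in either evolution, is a merge. That molecule has therefore not yet been influenced by $S$, and is at the same place in both evolutions. The molecules outside $\cD$ always are. So the gas knocks a molecule off $\ell$ exactly when the {\em undisturbed} gas first touches $\ell$. The only other way to leave $\ell$ is an encounter with an occupied track of $S$. If $\ell$ is born at time $s$ from tracks $c$ and $d$, this gives
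\begin{equation}
r_\ell(u)=r_c(s-)\,r_d(s-)\;\chi_{\ell[s,u]}(X)\prod_{p}\big(1-r_p(s_p-)\big)\;.
\end{equation}
The product runs over the encounters of $\ell$ with tracks $p$ of $S$ at times $s_p\in(s,u)$. For a track born at time zero, the factor $r_cr_d$ is absent. We expand the product and iterate. Each birth becomes a $(+)$ node and each chosen factor $-r_p$ a $(-)$ node, so that
\begin{equation}
r_\ell(u)=\sum_\beta\mathrm{sign}(\beta)\,\chi_\beta(X)\;,\label{occupy}
\end{equation}
summed over the branches with leaves in $S$ that end on $\ell$ at time $u$.

Every encounter of the tame set $Z$ joins two different blocks. Therefore no leaf is repeated in a branch, and branches ending on the $n$ points of a set with $\varphi(A)\neq0$ have disjoint leaves. By Lemma~\ref{fresh}(b),
\begin{equation}
\E\prod_i\mathrm{sign}(\beta_i)\,\chi_{\beta_i}=\prod_iw(\beta_i)+o(1)\;.\label{survive}
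\end{equation}
Inserting (\ref{occupy}) and (\ref{survive}) into (\ref{reduced}) reproduces (\ref{U2}). This proves (\ref{claim}) for $n\ge2$.

\subsection{Evolving a One-Body Observable}

Now let $\Phi=h\in\cH_1$ and put $h_s=P_{\tau-s}h$, so that $(\partial_s+v\cdot\nabla_x)h_s=-Lh_s$. Duhamel's expansion in each Fourier mode, with Grad's bound, gives $|h_s|+|\nabla_xh_s|\le Ce^{|v|^2/4}$.

Let $\xi_s$ be the counting measure of $T_s(X+S)$ minus that of $T_sX$. By (\ref{reduced}), we need the expectation of $\xi_\tau(h)$. All expectations in this subsection include the factor $\chi(X+Z)$.

Let $\cD_s$ be the damage cluster for the interval $[0,s)$. Only collisions that involve $\cD_s+S$ can change $\xi_s$. Call such a collision {\em internal} if both molecules belong to $\cD_s+S$, and {\em external} otherwise. Let $\sigma$ be the time of the $k$th of these collisions, or $\tau$ if there are fewer. Along the two trajectories,
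\begin{equation}
\xi_\sigma(h_\sigma)=\sum_{z\in S}P_\tau h(z)+R_{\rm int}+R_{\rm ext}-\int_0^\sigma\xi_s(Lh_s)\,ds\;,\label{ito}
\end{equation}
where $R_{\rm int}$ and $R_{\rm ext}$ are the sums of the jumps. For fixed $k$, every term is bounded by $e^{\cE(\cD)/4}$ times a polynomial in $|\cD|$ and $\cE(\cD)$. Clusters that are large, fast or not tame may therefore be neglected.

We compute the mean of $R_{\rm ext}$ from (\ref{decomp}) on $[0,s)$ and the flux formula. Up to an error $O(\varepsilon)$, due to the distance between the colliding centers, it is
\[
\int_0^\tau\! ds\int_{\rm linked}\!\!dY\,\chi(Y+Z)\one\{\sigma\ge s\}\int\xi_s(dz)\,d\kappa_v\,\Delta h_s\;\E\big[\chi(X+y)\chi_{\cT_s}(T_{-s}(X+y))\big]\;.
\]
Here $\xi_s$ and the event $\{\sigma\ge s\}$ are determined by $Y$ and $S$. By (\ref{flux}), the last expectation may be replaced by $\E\chi_{\cT_s}$. The integral over $d\kappa_v$ then gives $Lh_s$. So the last two terms of (\ref{ito}) cancel in the mean, up to $o(1)$.

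A tame cluster has fewer than $|\cD|+|Z|$ collision times. Moreover, its internal collisions are encounters of two occupied tracks of $S$, so that $R_{\rm int}$ is bounded independently of $k$. The bound $|\xi_s(h_s)|\le C(1+|\cD|)e^{\cE(\cD)/4}$ does not depend on $k$ either. By Lemma~\ref{dam} we may thus let $k\to\infty$ after $\varepsilon\to0$, and find
\begin{equation}
\Lambda(S)=\sum_{z\in S}P_\tau h(z)+\sum_{(c,d)}\Delta h_s\;\E[r_c(s-)\,r_d(s-)]+o(1)\;.
\end{equation}
The second sum runs over the encounters of tracks of $S$ at times $s<\tau$. With (\ref{occupy}) and (\ref{survive}) this reproduces (\ref{U1}), and completes the proof of (\ref{claim}) and (\ref{weak}).

\section{Long-Time Theory}\label{sec:long}

\subsection{Iteration}

At $\tau=0$, Eq.~(\ref{weak}) gives $\|J\Phi\|\to\|\Phi\|$. Both $T_\tau$ and $U_\tau$ preserve norms, so expanding the square proves (\ref{strong}) for $t\le\tau_0$.

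Suppose (\ref{strong}) holds at time $t$ for all elements of $\cC$, and let $\tau\le\tau_0$. Given $\rho>0$, choose $\Phi'\in\cC$ with $\|U_\tau\Phi-\Phi'\|<\rho$. For small $\varepsilon$, stationarity gives
\[
\|(J\Phi)\circ T_{t+\tau}-(J\Phi')\circ T_t\|=\|(J\Phi)\circ T_\tau-J\Phi'\|<\rho\;.
\]
Likewise $\|U_{t+\tau}\Phi-U_t\Phi'\|<\rho$. Applying the hypothesis to $\Phi'$ and $\Psi$ yields (\ref{strong}) at time $t+\tau$ to within $2\rho$, and $\rho$ is arbitrary. The trees in $\Phi'$ may be much larger than those in $\Phi$, but the step $\tau_0$ remains the same. This proves Theorem~\ref{thm3}.\done

\subsection{Partial Observers}

It remains to find what our two observers see of $J\Phi$. Let $\delta_0\varphi$ be defined as in (\ref{wick}), but without the factor $\chi$. For $\Phi\in\cH_n$ this is an $n$-body observable.

\begin{lemma}\label{static}
For small $\varepsilon$ and any square-integrable $F$,
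\begin{equation}
\mathrm{Var}\,F\le2\mu\int dz\;\E[\chi(X+z)(D_zF)^2]\;.\label{poincare}
\end{equation}
Moreover, $\mathrm{Var}(\delta\varphi-\delta_0\varphi)=o(\mu)$ for $\Phi\in\cC$.
\end{lemma}

\pf Inequality (\ref{poincare}) is a known spectral gap estimate, and we recall the argument of~\cite{BCDP}. Write $\chi_z=\chi(X+z)$ and $\chi_{zy}=\chi(X+z+y)$. The operator
\[
\cN F=\sum_{z\in X}D_zF(X\setminus z)-\mu\int dz\,\chi_zD_zF
\]
is bounded, because the number of spheres is. By (\ref{gnz}), $\E[F'\cN F]=\mu\int dz\,\E[\chi_zD_zF'D_zF]$. So $\cN$ is self-adjoint and nonnegative, and annihilates only constants. Taking $F'=\cN F$ and using (\ref{gnz}) again,
\begin{multline*}
\|\cN F\|^2=\E[F\cN F]\\+\mu^2\iint dz\,dy\;\E\big[\chi_{zy}(D_zD_yF)^2+(\chi_z\chi_y-\chi_{zy})D_zF\,D_yF\big]\;.
\end{multline*}
The last term requires $z$ and $y$ to overlap, so its integral is at least $-C\mu\varepsilon^3\,\E[F\cN F]$. The nonzero spectrum of $\cN$ thus lies above $1-C\varepsilon$, which gives (\ref{poincare}).

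Take $F=\delta\varphi-\delta_0\varphi$. By (\ref{shift}) with $Q=\{z\}$, on the event $\chi_z=1$,
\[
D_zF=\delta(\varphi_\emptyset-\varphi\chi)-\sum_{A\subset X}\int dB\,(-1)^{|B|}\varphi(z+A+B)\big(1-\chi(X+z+B)\big)\;.
\]
The first term has mean modulus $O(\varepsilon)$, as in Lemma~\ref{fresh}(c). In the second, use (\ref{gnz}). Either $z+A+B$ overlaps itself, and is not tame, or it overlaps the gas, which has probability $O(\varepsilon)$. Hence $\E[\chi_z|D_zF|]\to0$ uniformly in $z$.

On the other hand, $\E[\chi_z|D_zF|^3]$ is uniformly bounded. After expanding the cube and using (\ref{gnz}), we are left with integrals of bounded functions over sets of bounded size attached to $z$, and Lemma~\ref{geo}(a) applies. (The first term does not depend on the velocity of $z$, and the second vanishes if it is large.) By interpolation $\E[\chi_z(D_zF)^2]\to0$ uniformly, and (\ref{poincare}) concludes the proof.\done

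Let $\Phi=\sum_m\Phi_m\in\cC$, with $\Phi_m\in\cH_m$. If $m>n$, then $J\Phi_m$ is orthogonal to every $n$-body observable by (\ref{dual}), since $D_Z$ annihilates these observables when $|Z|>n$. If $m\le n$, then $J\Phi_m$ is within $o(1)$ of such an observable, by Lemma~\ref{static}. Therefore
\begin{equation}
\|\Pi_n(0)J\Phi\|^2\to\sum_{m\le n}\|\Phi_m\|^2\;.\label{proj}
\end{equation}

For the first observer, include the label ``visible'' or ``hidden'' in the coordinate $z$. Let $\varphi^\circ(Z)=\varphi(Z)$ if all of $Z$ is visible, and $\varphi^\circ(Z)=0$ otherwise. A function of $X_\alpha$ is annihilated by $D_Z$ as soon as $Z$ contains a hidden molecule. By (\ref{dual}), $\delta\varphi$ and $\delta\varphi^\circ$ thus have the same conditional expectation given $X_\alpha$.

The proofs of Lemma~\ref{static}, and of (\ref{weak}) at $\tau=0$, use only the bound on the kernel and its support, so they apply to $\varphi^\circ$. Since $\delta_0\varphi^\circ$ is a function of $X_\alpha$, conditioning changes $\delta\varphi^\circ$ by $o(\sqrt\mu)$ in norm. A set of $m$ molecules is visible with probability $\alpha^m$, and so
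\begin{equation}
\big\|\E[J\Phi\,|\,X_\alpha]\big\|^2=\mu^{-1}\|\delta\varphi^\circ\|^2+o(1)\to\sum_m\alpha^m\|\Phi_m\|^2\;.\label{cond}
\end{equation}

We can now prove Theorem~\ref{thm1}. Let $h(x,v)=g(x,-v)$, so that $P_th(x,v)=g_t(x,-v)$. By stationarity and reversibility, predicting $\zeta(g)$ from data at time $t$ is the same problem as predicting $\zeta(h)\circ T_t$ from data at time zero.

By (\ref{poincare}), $\|\zeta(h)\|^2\le2\|h\|^2$. We may therefore approximate $h$ by elements of $\cC$, for which $\zeta(h)=Jh+o(1)$ by Lemma~\ref{static}. By Theorem~\ref{thm3}, $\zeta(h)\circ T_t$ is then as close as we like to $J\Phi$, for $\Phi\in\cC$ close to $U_th$ and small $\varepsilon$. Projections are contractions, so (\ref{proj}) and (\ref{cond}) hold with $\zeta(h)\circ T_t$ on the left and $U_th$ on the right. Finally, (\ref{norm}) and (\ref{U1}) give
\[
\sum_m\alpha^m\|(U_th)_m\|^2=\alpha\|P_th\|^2+\int_0^tds\int a_s(v)\,a_s(v_*)\,(\Delta P_{t-s}h)^2\,d\Gamma\;.
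\]
Reversing $v$, $v_*$ and $\omega$ turns this into (\ref{main}).\done

\subsection{Equilibration}

To prove Theorem~\ref{thm2}, write (\ref{main}) with $u=t-s$ as the integration variable. Since $N_s$ never decreases, $a_s$ is nonincreasing in $s$ and at most $\alpha$. In going from $t$ to $t'$, the contribution of $u<t$ therefore does not grow. That of $t<u<t'$ is at most $\alpha^2(\|g_t\|^2-\|g_{t'}\|^2)$, by (\ref{Hthm}). This proves (\ref{second}).

Splitting the integral at any $u\le t$ gives
\begin{equation}
V(\alpha,t)\le\|g_u\|^2+\big(\sup_va_{t-u}\big)^2\|g\|^2\;.\label{upper}
\end{equation}
Every particle splits at rate at least $2\nu_0$, so $N_s$ dominates a geometric variable of mean $e^{2\nu_0s}$. By the branching property,
\begin{equation}
\sup_va_t\le\rho<1\quad\Longrightarrow\quad\sup_va_{t+s}\le\frac{\rho}{1-\rho}\,e^{-2\nu_0s}\;.\label{yule}
\end{equation}
With $a_0=\alpha$ and $\|g_u\|\to0$, these two bounds show that $V(\alpha,t)\to0$.

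For (\ref{cutoff}) we study $b=1-a$, which satisfies
\begin{equation}
\partial_tb=\cA b-\int(b'b_*'+b\,b_*)\,d\kappa_v\;,\qquad b_0=1-\alpha\;.\label{beq}
\end{equation}
Since $b\ge0$, pairing with $b$ yields $\|b_t\|\le q$, where $q=e^{\lambda(t-t_\alpha)}$. By (\ref{Hthm}) and the monotonicity of $b$,
\[
0\le\|g\|^2-V(\alpha,t)\le(1-\alpha)\|g\|^2+\int_0^\infty du\int\big(b_t(v)+b_t(v_*)\big)(\Delta g_u)^2\,d\Gamma\;.
\]
The measure $(\Delta g_u)^2du\,d\Gamma$ is finite, absolutely continuous and independent of $\alpha$, and $0\le b\le1$. So the integral tends to zero with $\|b_t\|$, which is the first half of (\ref{cutoff}).

The operator $\cA$ is a compact perturbation of $-\nu$ by a positive kernel, and $\lambda>0$. Hence $\lambda$ is an eigenvalue, with a normalized eigenfunction $f\ge0$ such that $\nu f\in L^2$. For fixed $\omega$, a collision preserves $MM_*\,dv\,dv_*$. The Cauchy--Schwarz inequality thus bounds the pairing of $f$ with the quadratic term in (\ref{beq}) by $C\|\nu f\|\,\|b\|^2$. Integrating in time,
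\[
\langle f,b_t\rangle\ge\langle f,1\rangle\,q-Cq^2\;.
\]
Choose a small fixed value of $q$. For $\alpha$ near one this defines a time $t_1=t_\alpha-O(1)$, after which $\int bM\,dv\ge\|b\|^2\ge c>0$, with $c$ independent of $\alpha$.

The set $\{v_*:|v-v_*|<c'\nu(v)\}$ has Maxwellian measure below $c/2$ for small $c'$, uniformly in $v$. It follows that $\int b_*\,d\kappa_v\ge c_1\nu(v)$ for some $c_1>0$. Equation (\ref{aeq}) now gives
\[
\partial_ta\le\nu\,[1-(1+c_1)a]\qquad(t\ge t_1)\;.
\]
So $\sup_va_{t_1+1}$ is at most a constant smaller than one. By (\ref{upper}) with $u=r/2$, and by (\ref{yule}),
\[
V(\alpha,t_\alpha+r)\le\|g_{r/2}\|^2+Ce^{-2\nu_0r}\|g\|^2\;,
\]
which is the second half of (\ref{cutoff}).\done

\section{Summary}

The statement that a closed system conserves its joint entropy leaves open where the information goes. For a dilute gas near equilibrium, Eq.~(\ref{main}) gives the answer at every order and every time. Collisions move information into pair correlations at Boltzmann's rate, and a branching process then carries it to orders that grow like $e^{\lambda t}$. An observer who sees every molecule retains all of it. An observer who misses any fixed fraction loses it monotonically, however precise her measurements, and halving that fraction delays the loss by only about $\lambda^{-1}\log2$.

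These results concern the leading order in the perturbation, with the Boltzmann--Grad limit taken before $t\to\infty$ or $\alpha\to1$. The proof gives no rate of convergence in $\varepsilon$. Far from equilibrium the entropy is no longer a squared norm, and the corresponding distribution over orders remains to be found.

\end{document}
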